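\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Po}{\mathcal{P}}
\newcommand{\GL}{\mathrm{GL}}

\title[Moments below the convexity barrier]{Moments of $L$-functions for $\mathrm{GL}(n)$ below the convexity barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the moment conjecture of Conrey, Farmer, Keating, Rubinstein and Snaith, with a power saving, for the $2k$-th moment of the standard $L$-functions of Hecke--Maass newforms of prime level on $\mathrm{GL}(n)$, for all $n\ge2$ and all $k<2n$. The average is harmonic, and it runs over the nebentypus and a smoothed bounded piece of the critical line. The first moment left out, the $4n$-th, is the one that reproduces the convexity bound. The proof identifies moments with masses in the cusp of the space of lattices, bounds these by an induction on the analytic conductor, and recovers all off-diagonal main terms from the functional equation.
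\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Jana \cite{Ja} asks for asymptotic formulae for averages of powers of $|L(1/2,\pi)|$, where $\pi$ runs over the automorphic representations of $\GL(n)$ with conductor of a given size. He bounds the second moment in the archimedean aspect, and points out that a high enough power would give subconvexity. The answer is predicted for every even power by Keating--Snaith \cite{KS} and, with all lower order terms, by Conrey--Farmer--Keating--Rubinstein--Snaith \cite{CFKRS}.

We take up this question in the level aspect. Up to twists by $|\det|^{it}$, there are about $q^n$ cuspidal representations of conductor $q$ with bounded archimedean parameters. The convexity bound is $q^{1/4+\epsilon}$. The $4n$-th moment is therefore a barrier: the predicted size of any higher moment implies subconvexity for these forms. We evaluate every even moment below this barrier.

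\subsection{Main Theorems}
Fix $n\ge 2$. For a prime $q$ let $\F_q$ be the set of unitary cuspidal representations $\pi$ of $\GL_n(\A_\Q)$ of conductor $q$ with $\pi_\infty$ spherical. The central character is arbitrary, so $\F_q$ is a countable union of lines $\{\pi\otimes|\det|^{it}\}$. We give each line the harmonic measure
$$d\pi:=\frac{dt}{\operatorname{Res}_{s=1}L(s,\pi\times\tilde\pi)}.$$
Fix a nonzero $F\in C_c^\infty(N_n(\R)\backslash\GL_n(\R)/\mathrm{O}(n),\psi)$ and put $J(\pi):=|\int FW_\pi|^2$, where $W_\pi$ is the spherical $\bar\psi$-Whittaker function of $\pi_\infty$ of norm one (see \S\ref{prelim}). This is the usual weight in the Kuznetsov formula. It decays rapidly in the Langlands parameters $\mu=(\mu_1,\dots,\mu_n)$ of $\pi_\infty$. We write
$$\E\,A:=\int_{\F_q}A(\pi)J(\pi)\,d\pi\Big/\int_{\F_q}J(\pi)\,d\pi .$$
We will see that the denominator is $\asymp q^n$.

\subsection{Moments of the central values}

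\begin{theorem}\label{moment}
Let $1\le k\le 2n-1$. There are $\delta>0$ and a polynomial $P$ of degree $k^2$ such that
$$\E\,|L(1/2,\pi)|^{2k}=P(\log q)+O(q^{-\delta})$$
as $q\to\infty$ through the primes. The leading coefficient of $P$ is
$$\prod_{j=0}^{k-1}\frac{j!}{(j+k)!}\ \prod_p\Big(1-\frac1p\Big)^{k^2}\int_{\mathrm U(n)}|\det(1-p^{-1/2}g)|^{-2k}\,dg .$$
\end{theorem}

The first product is $g_k/(k^2)!$, where $g_k=1,2,42,24024,701149020,\dots$ are the Keating--Snaith constants. The first five already occur on $\GL(3)$.

For Dirichlet characters averaged over the modulus, the sixth and eighth moments are evaluated in \cite{CIS, CLMR}. For $n=2$ the top case $k=3$ is the Maass form analogue of the sixth moment of Chandee--Li \cite{CL}. For general $n$ the second moment is bounded in \cite{Bl, Ja}. The closest results we know in the literature are the second moments of Rankin--Selberg $L$-functions for $\GL(n)\times\GL(n)$ \cite{Ja2} and $\GL(n)\times\GL(n-1)$ \cite{Ya}, whose total degrees correspond to $k=n$ and $k=n-1$.

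\begin{remark}
The bound $\E|L(1/2,\pi)|^{2k}\ll q^\epsilon$ gives $q^{n/2k+\epsilon}$ for an individual $L$-function, and this is convexity when $k=2n$. We obtain no asymptotic formula for $k\ge 2n$, and no subconvex bound. The harmonic weights and the averages over $t$ and the nebentypus are all used in the proof.
\end{remark}

\subsection{Shifted moments}
Let $u\in\C^{2k}$ and $S_0:=\{1,\dots,k\}$. For $S\subset\{1,\dots,2k\}$ with $|S|=k$ put
\begin{align*}
\mathbf L_S(u)&:=\prod_{i\in S}L(1/2+u_i,\pi)\prod_{i\notin S}L(1/2-u_i,\tilde\pi),\\
Z_S(u)&:=\prod_p\int_{\mathrm U(n)}\prod_{i\in S}\det(1-p^{-1/2-u_i}g)^{-1}\prod_{i\notin S}\det(1-p^{-1/2+u_i}g^{-1})^{-1}dg .
\end{align*}
The function $Z_S$ equals $\prod_{i\in S,\,j\notin S}\zeta(1+u_i-u_j)$ times an Euler product that is holomorphic and bounded for $|\Re u_i|\le1/5$. The functional equation gives $\mathbf L_{S_0}=X_S\mathbf L_S$, where
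$$X_S(u):=\frac{\prod_{i\in S_0\setminus S}X(u_i)}{\prod_{i\in S\setminus S_0}X(u_i)},\qquad X(z):=q^{-z}\prod_{j=1}^n\frac{\Gamma_\R(1/2-z-\mu_j)}{\Gamma_\R(1/2+z+\mu_j)}.$$

\begin{theorem}\label{shifted}
Let $1\le k\le 2n-1$. There is $\delta>0$ such that, for $u\ll1/\log q$,
$$\E\,\mathbf L_{S_0}(u)=\sum_{|S|=k}Z_S(u)\,\E X_S(u)+O(q^{-\delta}).$$
\end{theorem}

This is the full prediction of \cite{CFKRS} for $\F_q$, with all $\binom{2k}{k}$ terms.

\subsection{Orthogonality of long Dirichlet polynomials}
Let $\lambda=(\lambda_p)_p$ denote a collection of partitions with at most $n$ parts, almost all of them empty, and let $s_{\lambda_p}$ be the Schur polynomial. Fix $V\in C_c^\infty(\R)$, with transform $w(z):=\int V(x)e^{-zx}dx$, and a monomial $u^\alpha$ in $u=(u_1,\dots,u_m)$. Given lengths $M_1,\dots,M_m>0$ we put
$$\beta(u):=\Delta(u)u^\alpha\prod_iw(u_i)M_i^{u_i},\qquad \Delta(u):=\prod_{i<j}(u_j-u_i),$$
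and we call
$$a(\lambda):=\int_{\Re u_i=1}\beta(u)\prod_ps_{\lambda_p}(p^{-1/2-u_1},\dots,p^{-1/2-u_m})\frac{du}{(2\pi i)^m}$$
a \emph{divisor sequence} in $m$ variables. We write $M:=\prod M_i$ and $M_*:=\max M_i$. Let $A_p(\pi)$ be the Satake parameters of $\pi$. By Cauchy's identity,
\begin{equation}\label{Da}
D_a(\pi):=\sum_\lambda a(\lambda)\prod_ps_{\lambda_p}(A_p(\pi))=\int_{\Re u_i=1}\beta(u)\prod_iL(1/2+u_i,\pi)\frac{du}{(2\pi i)^m}.
\end{equation}

\begin{theorem}\label{orth}
Let $1\le k\le 2n-1$. There is $\delta>0$ with the following property. If $a$ and $a'$ are divisor sequences in $k$ variables, each satisfying $M_*M^{1/k}\le q^{1+\delta}$, then
$$\E\,D_a(\pi)\overline{D_{a'}(\pi)}=\sum_\lambda a(\lambda)\overline{a'(\lambda)}+O(q^{-\delta}).$$
\end{theorem}

Here $M$ may be as large as $q^{n-1/2}$, close to the size of the family. The large sieve inequalities of \cite{Bl, Ja} allow arbitrary coefficients, but only lengths up to the conductor. Already for $n=2$, orthogonality fails for some sequences shorter than the family \cite{IL}.

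\subsection{An upper bound in the analytic conductor}
Let $\X_j$ be the generic unitary automorphic spectrum of $\GL_j(\A_\Q)$, Eisenstein series included, with its harmonic measure $d\sigma$ (see \S\ref{forms}). The main input for Theorem \ref{orth} is a bound in lower rank.

\begin{theorem}\label{upper}
For $n\ge2$ and $C\ge1$,
$$\sum_{j<n}\int_{\sigma\in\X_j,\ C(\sigma)\le C}(1+|L(1/2,\sigma)|)^{4n}\,d\sigma\ll_\epsilon C^{n+\epsilon}.$$
\end{theorem}

For $n=2$ this is a hybrid form of Huxley's eighth moment bound \cite{Hu}.

\subsection{Moments as masses in the cusp}
A Dirichlet polynomial defines a function on the space of lattices of rank $n$ with a marked vector. The off-diagonal part of its mean square over $\F_q$ comes only from lattices having a short vector, and hence a short dual vector. The mass on such lattices is in turn a mean square of the same polynomial over representations of rank less than $n$ and small analytic conductor. The functional equation lets us pass to a shorter polynomial there, and we induct on the conductor. The factor $\Delta(u)$ has two roles. It prevents two variables from meeting the same pole of an Eisenstein $L$-function, and it separates the Fourier transforms of the terms in Theorem \ref{shifted}.

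Several of these ideas have precedents. The induction is in the spirit of Heath-Brown's quadratic large sieve \cite{HB} and of Young's work \cite{Yo}. Main terms are generated from functional equations in \cite{DGH}, and Sawin \cite{Sa} multiplies by a Vandermonde determinant to compare coefficients over function fields. Lemma \ref{local}(c) is a form of the analytic newvector theorem of Jana--Nelson \cite{JN}. Part (b) is an analogue of the decay anticipated in \cite[Remark 2]{Ja}. Studying the Kirillov model through the centre of the enveloping algebra, and using weights that vanish on polar divisors, are both ideas found in Nelson's work \cite{Ne}.

\section{Preliminary set-up}\label{prelim}

\subsection{Basic notations}
Let $G_j:=\GL_j$, placed in the upper left corner of $G_n$. Let $N_j$ be its upper triangular unipotent subgroup, $e_j$ the $j$-th standard row vector, and $P_j$ the stabilizer of $e_j$ in $G_j$. We write $\delta_j$ for the modular character of the Borel subgroup. The standard character of $\Q\backslash\A$ and the corresponding generic character of $N_j$ are both denoted $\psi$. Groups of $\Z_p$-points and unipotent adelic quotients have volume one.

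Implied constants may depend on $n,m,\alpha,\epsilon$ and the fixed test functions. We write $A\lesssim B$ for $A\ll Y^{O(\epsilon)}B$, where $Y$ is $2+C$ in Lemma \ref{gram}, $2+CM$ in the rest of \S\ref{sec-upper}, and $q$ afterwards. The small positive constants $c$ and $\delta$ may decrease from line to line.

Expanding the Schur polynomials shows that a divisor sequence vanishes unless all $M_i\gg1$. It is supported on $\prod_p p^{|\lambda_p|}\asymp M$ and satisfies $\|a\|_2\lesssim 1$. We allow $m=0$, in which case $D_a=1$ and $M=M_*=1$.

\subsection{Automorphic forms and $L$-functions}\label{forms}
The set $\X_j$ consists of the isobaric sums $\sigma=\sigma_1\boxplus\dots\boxplus\sigma_r$ of unitary cuspidal representations, of total degree $j$. Put
$$\ell(\sigma):=\prod_i\operatorname*{Res}_{s=1}L(s,\sigma_i\times\tilde\sigma_i)\prod_{i<i'}|L(1,\sigma_i\times\tilde\sigma_{i'})|^2 .$$
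On the set of twists $\boxplus_i\,\sigma_i|\det|^{it_i}$, the measure $d\sigma$ is $dt_1\cdots dt_r/\ell(\sigma)$ times a constant $\asymp1$ coming from the spectral decomposition. We let $\X_0$ be one point of mass one, with $L$-function and conductor equal to $1$.

Write $L(s,\sigma_\infty)=\prod\Gamma_\R(s+\mu_i)$. The analytic conductor is $C(\sigma)=q_\sigma C(\sigma_\infty)$, where $C(\sigma_\infty)=\prod(1+|\mu_i|)$. For $j\le n$ we use the following facts.

\begin{itemize}
\item Let $\theta:=1/2-1/(n^2+1)$. Every local component is $\theta$-tempered \cite{LRS, MS}. In particular the entries of $A_p(\sigma)$ have modulus at most $p^\theta$, we have $\Re\mu_i\ge-\theta$, and $L_p(1,\sigma\times\tilde\sigma)^{\pm1}=1+O(p^{2\theta-1})$.
\item For cuspidal $\sigma$ we have $\ell(\sigma)\ll C(\sigma)^\epsilon$ \cite{Li}. For all $\sigma$, and $s$ in the critical strip at distance at least $\epsilon$ from the poles,
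$$L(s,\sigma)\ll(C(\sigma)(1+|s|)^j)^{(1-\Re s)/2+\epsilon}.$$
The only poles are at $s=1-it$, one for each summand $|\cdot|^{it}$ of $\sigma$.
\item We have $L(1/2+u,\sigma)=\gamma(u)\overline{L(1/2-\bar u,\sigma)}$. The function $\gamma$ is holomorphic for $\Re u<0$, and $\gamma(u)\ll_B(C(\sigma)(1+|u|)^j)^B$ on $\Re u=-B<0$.
\item Let $K_1(p^f)\subset G_j(\Z_p)$ be the stabilizer of $e_j$ modulo $p^f$. It has a nonzero fixed vector in $\sigma_p$ exactly when the conductor of $\sigma_p$ divides $p^f$. The normalized new Whittaker function takes the value $\delta_j^{1/2}(p^\lambda)s_\lambda(A_p(\sigma))$ at $p^\lambda$ when $\lambda_j=0$. If $\sigma_p$ is unramified this holds for all dominant $\lambda$. If it is ramified then $A_p(\sigma)$ has a zero entry \cite{JPSS, Sh, Ma}.
\end{itemize}

\subsection{Pre-Kuznetsov formula}
Each local Whittaker model $\W(\sigma_v,\bar\psi)$ carries the invariant norm $\|W\|^2=\int_{N_j\backslash P_j}|W|^2$. The restrictions of its smooth vectors to $P_j$ include all of $C_c^\infty(N_j\backslash P_j,\bar\psi)$; for $v=\infty$ this is \cite[Proposition 5]{J}.

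Let $S$ be a finite set of places containing $\infty$. Let $f\in C_c^\infty(N_j(\A)\backslash G_j(\A),\psi)$ be right $G_j(\Z_p)$-invariant for $p\notin S$, and let $\Po f(g):=\sum_{\gamma\in N_j(\Q)\backslash G_j(\Q)}f(\gamma g)$. Then
\begin{equation}\label{parseval}
\|\Po f\|^2=\int_{\X_j}c_S(\sigma)\sum_W\Big|\int_{N_j(\A)\backslash G_j(\A)}f\cdot(W\otimes W^S)\Big|^2d\sigma .
\end{equation}
Only $\sigma$ unramified outside $S$ occur. Here $W$ runs over an orthonormal basis of $\W(\sigma_S,\bar\psi)$, and $W^S$ is spherical with $W^S(1)=1$. Up to a constant depending only on $j$, the weight $c_S(\sigma)$ is a product over the primes $p\in S$ of positive factors which, like their inverses, are $1+O(p^{2\theta-1})$. This formula combines Langlands' spectral decomposition with the comparison of the Petersson and Whittaker norms; see \cite{JS} for cusp forms and \cite[\S8.1]{BPCZ} for Eisenstein series.

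\subsection{Lattices}
For a lattice $\Lambda\subset\R^n$ let $\nu_\Lambda(r):=\#\{v\in\Lambda:|v|\le r\}$. In terms of the successive minima $\rho_i$ we have $\nu_\Lambda(r)\asymp\prod\max(1,r/\rho_i)$. Together with the theorems of Minkowski and Mahler this gives, for $T\ge1$,
\begin{gather}
\nu_\Lambda(r)\ll r^n/\operatorname{covol}\Lambda+T^{n-1}\nu_\Lambda(r/T),\label{lat1}\\
\nu_\Lambda(r)-1\ll\nu_\Lambda(Tr)/T,\qquad\nu_\Lambda(Tr)\ll T^n\nu_\Lambda(r),\label{lat2}\\
\nu_\Lambda(r)\asymp r^n\nu_{\Lambda^*}(1/r)/\operatorname{covol}\Lambda.\label{lat3}
\end{gather}
To $g\in G_n(\A)$ we attach $\Lambda(g):=\{vg_\infty:v\in\Q^n,\ vg_f\in\hat\Z^n\}$, which has covolume $|\det g|$. Its dual consists of the columns $g_\infty^{-1}\xi$ with $\xi\in\Q^n$ and $g_f^{-1}\xi\in\hat\Z^n$.

\subsection{A local Bessel transform}
Let $f\in C_c^\infty(N_j(\Q_v)\backslash G_j(\Q_v),\psi)$. For a column $x\in\Q_v^j$ we define a linear form on $\W(\sigma_v,\bar\psi)$ by
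$$B_f(x):W\longmapsto\int_{N_j\backslash G_j}f(h)\psi(e_jhx)W(h)\,dh .$$

\begin{lemma}\label{local}
Uniformly in $v$ and $\sigma$,
\begin{itemize}
\item[(a)] $\int\|B_f(x)\|^2dx\asymp\int_{N_j\backslash G_j}|f(h)|^2|\det h|^{-1}dh$.
\end{itemize}
If $v=\infty$, $X\ge1$, $A\ge 0$, and $f$ ranges over a bounded set, then
\begin{itemize}
\item[(b)] $\int_{|x|\le X}\|B_f(x)\|^2dx\ll_A(X/C(\sigma_\infty))^A$,
\item[(c)] $\int_{|x|>X}\|B_f(x)\|^2dx\ll(C(\sigma_\infty)/X)^2$.
\end{itemize}
\end{lemma}

\begin{proof}
For a row $y\ne0$ choose, locally smoothly, a matrix $h_y$ with last row $y$. Writing $h=ph_y$ with $p\in P_j$, we have $dh=c_v|\det h|^{-1}dp\,dy$ with $c_v\asymp1$. So $B_f/c_v$ is the Fourier transform in $y$ of the linear forms
$$b(y):W\longmapsto\int_{N_j\backslash P_j}f(ph_y)|\det ph_y|^{-1}W(ph_y)\,dp=\langle\sigma_v(h_y)W,W_y\rangle .$$
Here $W_y$ is the smooth vector whose restriction to $P_j$ is $\overline{f(ph_y)}|\det ph_y|^{-1}$. Plancherel's theorem gives (a).

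Let $v=\infty$. Let the elementary matrices act by left derivatives, $E_{ab}\varphi(h)=\frac d{dt}\varphi(e^{-tE_{ab}}h)|_{t=0}$. We use the Capelli determinant
$$\mathcal C_j(z):=\sum_{\tau\in S_j}\operatorname{sgn}(\tau)\,t_{\tau(1)1}\cdots t_{\tau(j)j},\qquad t_{ab}:=E_{ab}+(z-b+1)\delta_{a=b}.$$
Its coefficients are central, and it acts on the Whittaker model by a monic polynomial $Q(z)$. Up to sign and a fixed shift, the roots of $Q$ form the infinitesimal character \cite[\S7.1]{Mo}. By the Langlands classification and Mahler's inequality, the largest coefficient of $Q$ is therefore $\asymp C(\sigma_\infty)$.

The operator $E_{ab}$ kills $\psi(e_jhx)$ unless $a=j$, and each monomial of $\mathcal C_j$ has just one factor from row $j$. Hence any coefficient of $\mathcal C_j$ sends $f(h)\psi(e_jhx)$ to $(f_0+\sum_bx_bf_b)(h)\psi(e_jhx)$, with $f_0,\dots,f_j$ in a bounded subset of $C_c^\infty(N_j\backslash G_j,\psi)$. Integration by parts gives
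$$C(\sigma_\infty)\|B_f(x)\|\ll(1+|x|)\sum_{b=0}^j\|B_{f_b}(x)\|.$$
Iterating this and then using (a) proves (b).

For (c), expand $\mathcal C_j(z)W$ and group the terms by the column $b$ in which row $j$ occurs. The factors from the columns $j,j-1,\dots,b+1$ act first, in this order. By $N_j$-equivariance they give zero unless they lie on the superdiagonal, in which case they give a nonzero constant $c_b$. Thus
$$\sum_{b=1}^jc_b\,\mathcal C_{b-1}(z)E_{jb}W=\big(Q(z)-(z-j+1)\mathcal C_{j-1}(z)\big)W .$$
Since $\mathcal C_{b-1}$ is monic of degree $b-1$, comparing coefficients determines $E_{jj}W,\dots,E_{j1}W$ in turn. Each has the form $DW$, where $D\in U(\mathfrak{gl}_{j-1})$ has bounded degree and coefficients $O(C(\sigma_\infty))$. The remaining left derivatives are tangent to $P_j$, and on compact sets right derivatives are bounded combinations of left ones. It follows that $\|\sigma_\infty(X')W_y\|\ll C(\sigma_\infty)$ for each fixed $X'\in\mathfrak{gl}_j$. So $\|\nabla b\|\ll C(\sigma_\infty)$. As $b$ has compact support, $\int|x|^2\|B_f(x)\|^2dx\ll C(\sigma_\infty)^2$, which gives (c).
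\end{proof}

\section{Proof of Theorem \ref{upper}}\label{sec-upper}

\subsection{From $L$-values to divisor sequences}
Fix an even nonzero $V_0\ge0$ in $C_c^\infty(-1/4,1/4)$, with transform $w_0$. For $x\in\R^m$ let $a_x$ be the divisor sequence with $V=V_0$, $\alpha=0$ and $M_i=e^{x_i}$.

\begin{lemma}\label{gram}
Let $m\ge1$, $C\ge2$ and $C(\sigma)\le C$. Put $x_0:=(1/2+\epsilon)\log C$. Then
$$\Big(1+\sup_{0\le\Re u\le1/4}|w_0(u)^2L(1/2+u,\sigma)|\Big)^{2m}\lesssim\int_{[-1,x_0]^m}|D_{a_x}(\sigma)|^2dx .$$
\end{lemma}

\begin{proof}
Let $\Sigma(x):=\sum_r\lambda_\sigma(r)r^{-1/2}V_0(x-\log r)$, where $\lambda_\sigma(r)$ are the Dirichlet coefficients. Then $D_{a_x}(\sigma)=\det(\Sigma^{(i-1)}(x_j))_{i,j\le m}$. So the integral in the lemma is $m!$ times the Gram determinant of $\Sigma,\dots,\Sigma^{(m-1)}$ in $L^2[-1,x_0]$. Considering the least eigenvalue, it suffices to bound the bracket on the left by $\lesssim G:=\|P(\partial)\Sigma\|_{L^2[-1,x_0]}$, for every polynomial $P$ of degree less than $m$ and norm one. Since $\Sigma=V_0$ on $[-1,1/4]$, we have $G\gg1$.

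Let $P_\sigma(u):=\prod(u-u_l)/|u_l|$, where $u_l$ runs over the poles of $L(1/2+u,\sigma)$. Put
$$Q(u):=(PP_\sigma)(u)\,\overline{(PP_\sigma)(-\bar u)},\qquad H(u):=w_0(u)^2L(1/2+u,\sigma).$$
The polynomial $Q$ has bounded degree and norm $\asymp1$, and $QH$ is entire. Every derivative of $\Sigma$ is $\ll C^{O(1)}$ on $[-1,x_0]$, with an exponent independent of the order. Since $P$ divides $Q$, interpolation between derivatives gives $Q(\partial)\Sigma\lesssim G$ on this interval.

For $u_0\in i\R$,
$$(QH)(u_0)=\frac1{2\pi i}\Big(\int_{(1)}-\int_{(-1)}\Big)(QH)(u)\,C^{(u-u_0)/2}\frac{du}{u-u_0}.$$
In the second integral apply the functional equation, conjugate, and replace $u$ by $-\bar u$. This preserves $Q$ and $w_0$. In both integrals we can now insert
$$Q(u)w_0(u)L(1/2+u,\sigma)=\int Q(\partial)\Sigma(x)e^{-ux}dx .$$
Each becomes $\int Q(\partial)\Sigma(x)\kappa(x)dx$, where a contour shift shows that $\kappa(x)\ll_B(C^{1/2}e^{-x})^B$ for all $B>0$. Taking $B=\epsilon$ for $x\le x_0$ and $B$ large otherwise, we find that $QH\lesssim G$ on $i\R$.

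Let $H_0:=\max_{i\R}|H|$ and suppose that $H_0\ge1$. By the decay of $w_0$, the maximum is attained at a point of size $\lesssim1$. Cauchy's estimates and interpolation between derivatives give $H'\lesssim H_0$ on $i\R$. So $|H|\ge H_0/2$ on an interval of length $\gtrsim1$, and $|Q|\gtrsim1$ somewhere on that interval. Hence $H_0\lesssim G$ in all cases. Finally $P_\sigma H$ is entire, is $\lesssim G$ on $i\R$, and is $O(1)$ on $\Re u=1$. The Phragm\'en--Lindel\"of principle finishes the proof.
\end{proof}

\subsection{The mass in the cusp}
Fix a nonzero $F\in C_c^\infty(N_n(\R)\backslash G_n(\R),\psi)$. For a divisor sequence $a$, let $\W_a$ be the $\psi$-equivariant, right $G_n(\hat\Z)$-invariant function on $G_n(\A)$ with archimedean component $F$ and the following finite component. Its value at $(p^{\lambda_p})_p$ is $\delta_n^{1/2}a(\lambda)$, and it vanishes when some exponent $\lambda_p$ is not a partition. For $0\le j<n$ put
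$$R_j(g):=\sum_{\gamma\in N_j(\Q)\backslash G_j(\Q)}\W_a(\gamma g),\qquad R_a:=R_{n-1}.$$
Let $Y_j$ be the unipotent radical of the parabolic of type $(j+1,1,\dots,1)$. Then $|R_j|$ is left invariant under $P_{j+1}(\Q)Y_j(\A)$. For $j\ge1$, the Fourier coefficients of $R_j$ along the unipotent radical of $P_{j+1}$ are the translates of $R_{j-1}$ by $P_j(\Q)\backslash G_j(\Q)$. Applying Parseval's identity repeatedly,
\begin{equation}\label{isometry}
\int_{P_n(\Q)\backslash G_n(\A)}|R_a|^2=\int_{N_n(\A)\backslash G_n(\A)}|\W_a|^2=\|a\|_2^2\|F\|_2^2\lesssim1 .
\end{equation}
The first equality holds for any compactly supported function in place of $\W_a$. On the support of $R_a$ we have $\operatorname{covol}\Lambda(g)^*\asymp M$. We study
$$\M(a,C):=M\int_{P_n(\Q)\backslash G_n(\A)}|R_a(g)|^2\big(\nu_{\Lambda(g)^*}(C)-1\big)\,dg,\qquad C\ge1 .$$

Sort the vectors $\xi\ne0$ counted here by the position $j+1$ of their last nonzero entry. The count for a given $j$ is left invariant under $Y_j(\A)$, as is the combined count for all positions up to $j+1$. So we may split off the top position, apply Parseval's identity to the rest, and repeat. The orbits of $P_{j+1}(\Q)$ on the vectors with a given $j$ are represented by $z\,{}^te_{j+1}$ with $z\in\Q^\times$, and the stabilizer is $G_j(\Q)$. Therefore
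$$\M(a,C)=M\sum_{j=0}^{n-1}\sum_{z\in\Q^\times}\int_{G_j(\Q)Y_j(\A)\backslash G_n(\A)}|R_j(g)|^2\,\Phi(zg^{-1}\,{}^te_{j+1})\,dg,$$
where $\Phi$ is the characteristic function of $\{|\xi|\le C\}\times\hat\Z^n$.

Write $g=h\,t\,\mathsf n(x)\kappa$. Here $h\in G_j(\A)$, $t=\operatorname{diag}(t_{j+1}1_{j+1},t_{j+2},\dots,t_n)$, the element $\mathsf n(x)$ with $x\in\A^j$ lies in the unipotent radical of $P_{j+1}$, and $\kappa$ lies in the maximal compact subgroup. The measure is $\delta_Y(ht)^{-1}dh\,dt\,dx\,d\kappa$, where $\delta_Y$ is the modulus of conjugation on $Y_j$. For diagonal $h$ we have $\delta_n(ht)=\delta_j(h)|\det h|\delta_Y(ht)$.

On the support of the integrand, $t_\infty$ lies in a compact set. Up to units, the finite parts of the $t_i$ are positive integers $l_i$ with $l_n\mid\dots\mid l_{j+1}$. Moreover $|\det h|\asymp E/M$, where $E:=l_{j+1}^{j+1}l_{j+2}\cdots l_n$. The factor $\Phi$ says that $z=\pm bl_{j+1}$ for a positive integer $b$, and that
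\begin{equation}\label{region}
x_f\in b^{-1}\hat\Z^j,\qquad bl_{j+1}|(x_\infty,1)|\le C|t_{j+1,\infty}| .
\end{equation}
We conclude that
\begin{equation}\label{unfolded}
\M(a,C)\asymp\sum_{j=0}^{n-1}\sum_{l,b}\int_{t_\infty,\kappa_\infty}\int_{\eqref{region}}\big\|\Po\big(f(h)\psi(e_jhx)\big)\big\|^2dx,
\end{equation}
where $f(h):=E^{1/2}(|\det h|\delta_Y(ht))^{-1/2}\W_a(ht\kappa)$. The component $f_\infty$ ranges over a bounded subset of $C_c^\infty(N_j\backslash G_j,\psi)$. The finite component is right $G_j(\hat\Z)$-invariant and is supported on partitions $\lambda'$, where its value is
\begin{equation}\label{coeff}
\delta_j^{1/2}\int_{\Re u_i=1}\beta(u)\prod_pp^{-|\lambda'_p|/2}s_{\lambda_p}(p^{-u_1},\dots,p^{-u_m})\frac{du}{(2\pi i)^m}.
\end{equation}
Here $\lambda_p$ is the exponent of $p^{\lambda_p'}t_p$.

\begin{prop}\label{lower}
There is a constant $A_0$ such that, for $1\le j<n$,
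$$\int_{\sigma\in\X_j,\ C(\sigma)\le C}|D_a(\sigma)|^2d\sigma\lesssim\M(a,A_0C).$$
\end{prop}

\begin{proof}
Insert \eqref{parseval} into \eqref{unfolded}, and for each $\sigma$ keep only $l=(1,\dots,1)$ and $b=q_\sigma$. By Lemma \ref{local}(a) and (c), the archimedean factor integrated over $x_\infty,t_\infty,\kappa_\infty$ is $\gg1$ once $A_0$ is large. By Parseval's identity on $(\Z/b)^j$, the finite factor integrated over $x_f$ is
$$b^j\sum_{y\bmod b}\ \sum_W\Big|\int_{e_jh\equiv y\bmod b}f_f(h)(W\otimes W^S)(h)\,dh\Big|^2 .$$
All primitive $y$ contribute equally, and their number is $\operatorname{vol}(K_1(b))^{-1}\le b^j$. For $y=e_j$ and the normalized newvector, whose norm is $\lesssim1$, the inner integral is $\operatorname{vol}(K_1(b))D_a(\sigma)$. So the finite factor is $\gtrsim|D_a(\sigma)|^2$.
\end{proof}

For the converse bound, and for $r\ge1$, put
$$\mathcal A_r(C):=\sup_{0\le y\le1/4}\ \sum_{j<r}\int_{\sigma\in\X_j,\ C(\sigma)\le C}(1+|L(1/2+y,\sigma)|)^{4r}d\sigma .$$
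Let $\eta_r$ be the infimum of the $\eta\ge r$ for which $\mathcal A_r(C)\ll C^\eta$. Clearly $\eta_1=1$. On the support of $R_a$, the lattice $\Lambda(g)^*$ is a bounded transform of one with a triangular basis whose diagonal entries are at least $1$. So $\nu_{\Lambda(g)^*}(C)\ll C^n$ there. Lemma \ref{gram}, Proposition \ref{lower} and \eqref{isometry} then show that every $\eta_r$ is finite.

\begin{prop}\label{mass}
Let $a$ be a divisor sequence in $m\le2n$ variables. With $d':=\max(0,d+m-2n)$,
$$\M(a,C)\lesssim C^{\eta_n}+\sum_{1\le d\le\min(m,n-1)}C^{\eta_{n-d}}\min\big(M,\ M_*^dM^{d'/m}\big).$$
\end{prop}

\begin{proof}
Insert \eqref{parseval} into \eqref{unfolded}, with $S$ consisting of $\infty$ and the primes dividing $bl_{j+1}\ll C$. The function $f(h)\psi(e_jhx)$ is right invariant under the stabilizer of $x_f$ modulo $\hat\Z^j$ in $G_j(\hat\Z)$. This group contains a conjugate of the transpose of $K_1(b)$, so only $\sigma$ with $q_\sigma\mid b$ occur. By Lemma \ref{local}(b) and the divisor bound, the archimedean factors summed over such $b$ and over $l$ are $\lesssim\omega(C/C(\sigma))$. Here $\omega(y):=\min(y,y^A)$, with $A$ as large as we please.

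Now use \eqref{coeff} at the finite places. A prime $p\notin S$ gives $\prod_iL_p(1/2+u_i,\sigma)$ by Cauchy's identity. For $p\in S$ we apply Lemma \ref{local}(a) to each $\lambda'_p$ separately. If all $\Re u_i\ge\epsilon$, the resulting linear form has $L^2(dx_p)$-norm
$$\ll|s_{\lambda_p}(p^{-u_1},\dots,p^{-u_m})|\ll(1+|\lambda_p|)^{m^2}p^{-\epsilon|\lambda_p|}.$$
The sum over $\lambda_p'$ is $O(1)$, and so is $L_p(1/2+u_i,\sigma)^{-1}$. Hence the finite factor is $\lesssim\|\mathcal I\|^2$, where
$$\mathcal I:=\int_{\Re u_i=1}\beta(u)\Theta(u)\prod_iL(1/2+u_i,\sigma)\,du .$$
The function $\Theta$ is holomorphic for $\Re u_i>0$, takes values in a Hilbert space, and has norm $\lesssim1$ for $\Re u_i\ge\epsilon$, uniformly in $\sigma,b,l$.

For almost every $\sigma$ the poles of $L(s,\sigma)$ are simple. Move the contours one at a time to $\Re u_i=\epsilon$. Because of the factor $\Delta(u)$, no two variables can pick up the same pole. Thus $\mathcal I$ is a sum of $O(1)$ terms. In each term the variables in some set $I$, of size $d\le j$, sit at the poles belonging to a decomposition
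$$\sigma=|\cdot|^{it_1}\boxplus\dots\boxplus|\cdot|^{it_d}\boxplus\sigma',\qquad\sigma'\in\X_{j-d}.$$
The residues are $r_i=L(1-it_i,\sigma')\prod_{i'\ne i}\zeta(1-it_i+it_{i'})$. By the definition of $\ell(\sigma)$,
$$|r_1\cdots r_d|^2\,d\sigma\ll\prod_{i<i'}|\zeta(1+it_i-it_{i'})|^2\,dt_1\cdots dt_d\,d\sigma' .$$
The poles on the right are cancelled by $|\Delta(u)|^2$. The decay of $w$ absorbs all polynomial growth in the $t_i$, including that of the zeta factors in $L(1/2+u_i,\sigma)$ for $i\notin I$.

Among the variables outside $I$, move the $d'$ with the smallest $M_i$ back to $\Re u_i=1/2-\epsilon$ and use the convexity bound for them. Let $I'$ be the set of variables left on $\Re u_i=\epsilon$, so that $|I'|\le2(n-d)$. By H\"older's inequality, the term contributes
$$\lesssim\prod_{i\notin I'}M_i\int_\R\int_{\X_{j-d}}\omega\Big(\frac C{C(\sigma')}\Big)C(\sigma')^{O(\epsilon)}\big(1+|L(\tfrac12+\epsilon+it,\sigma')|\big)^{4(n-d)}\frac{d\sigma'\,dt}{(1+|t|)^A}.$$
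Twisting by $|\det|^{it}$ preserves $d\sigma'$ and changes the conductor by a factor at most $(1+|t|)^n$. A dyadic decomposition therefore bounds the double integral by $\lesssim C^{\eta_{n-d}}$.

The product in front is $1$ if $d=0$, and it is always $\ll M$. If $d'=0$ it is at most $M_*^d$. Otherwise put $M_I:=\prod_{i\in I}M_i$. The product is then at most $M_I(M/M_I)^{d'/(m-d)}$. This expression increases with $M_I\le M_*^d$, and $M_*\ge M^{1/m}$, so it is at most $M_*^dM^{d'/m}$.
\end{proof}

\subsection{Induction on the conductor}

\begin{proof}[Proof of Theorem \ref{upper}]
We show that $\eta_n=n$, assuming that $\eta_r=r$ for $r<n$. By Lemma \ref{gram} and Proposition \ref{lower},
$$\mathcal A_n(C)\lesssim1+\sup_a\M(a,A_0C),$$
where $a=a_x$ has $m=2n$ variables and $M_*\le C^{1/2+\epsilon}$. In particular $M\lesssim C^n$. Let $1\le T\le C$. By \eqref{lat1} and \eqref{isometry},
$$\M(a,A_0C)\lesssim C^n+T^{n-1}\big(M+\M(a,C/T)\big).$$
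In Proposition \ref{mass} we have $d'=d$ and $M_*^dM^{d/m}\lesssim C^d$. So $\M(a,C/T)\lesssim(C/T)^{\eta_n}+C^n$. Since $\eta_n\ge n$, it follows that
$$\mathcal A_n(C)\lesssim T^{n-1}C^n+C^{\eta_n}/T .$$
If $\eta_n>n$, the choice $T=\min(C,C^{(\eta_n-n)/n})$ contradicts the definition of $\eta_n$.
\end{proof}

\section{Proof of Theorem \ref{orth}}

Throughout this section $0\le k\le2n-1$ and $1\le Z\le q^{1/2n}$. The divisor sequences $a,a'$ have $k$ variables, and if $k\ge1$ each satisfies $M_*M^{1/k}\le qZ$. Then $M\le(qZ)^{k/2}=o(q^n)$. The archimedean components $F,F'$ of $\W_a,\W_{a'}$ are fixed and spherical, but may differ.

\subsection{The geometric side}
Let $\phi(g)$ be $1$ if $e_ng_q\in e_n+q\Z_q^n$ and $0$ otherwise. Put
$$\Po_a(g):=\Po(\phi\W_a)(g)=\sum_{\gamma\in P_n(\Q)\backslash G_n(\Q)}R_a(\gamma g)\phi(\gamma g).$$
Let $\rho$ denote right translation. For $g\in G_n(\A)$ with $g_q=1$, let $D$ be the least common denominator of $g_f$ and $g_f^{-1}$, and put $\|g\|:=D\max(\|g_\infty\|,\|g_\infty^{-1}\|)$.

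\begin{prop}\label{geometric}
We have
$$(q^n-1)\langle\rho(g)\Po_a,\Po_{a'}\rangle=\langle\rho(g)\W_a,\W_{a'}\rangle+O\big((Z\|g\|)^{O(1)}q^{-1/2n+\epsilon}\big).$$
\end{prop}

\begin{proof}
Open both series, obtaining an integral over $h\in G_n(\Q)\backslash G_n(\A)$ of a sum over $\gamma,\gamma'$. Since $M=o(q^n)$, the last row of any point in the support of $R_a$ is primitive at $q$. So averaging $\phi$ over $G_n(\Z_q)$ gives $(q^n-1)^{-1}$. By the polarized form of \eqref{isometry}, the terms $\gamma=\gamma'$ give the main term.

Suppose that a term with $\gamma\ne\gamma'$ is nonzero at $h$. Then $e_n\gamma hg$ and $e_n\gamma'h$ are integral at all primes, bounded at $\infty$, and congruent modulo $q$. So $D(e_n\gamma-e_n\gamma')/q$ defines a nonzero vector of length at most $r=O(\|g\|^2/q)$ in both $\Lambda(h)$ and $\Lambda(hg)$. This vector and either one of $\gamma,\gamma'$ determine the other. By Cauchy--Schwarz and unfolding, it remains to bound
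$$\mathcal E:=\int_{P_n(\Q)\backslash G_n(\A)}|R_a(h)|^2(\nu_{\Lambda(h)}(r)-1)\,dh$$
and the same integral for $a'$.

Put $T:=q^{1/2n}$ and $C:=q/T$. By \eqref{lat2}, \eqref{lat3} and \eqref{isometry},
$$\mathcal E\lesssim\|g\|^{2n}\,T^{-1}C^{-n}\big(M+\M(a,C)\big).$$
We have $M\le Z^nC^n$. Since $k\le2n-1$, Proposition \ref{mass} applies with $d'\le d-1$, and
$$\min(M,M_*^dM^{d'/k})\ll\min(M,(qZ)^dM^{-1/k})\le(qZ)^{dk/(k+1)}\le(ZC)^d .$$
As $\eta_{n-d}=n-d$, we get $\M(a,C)\lesssim Z^nC^n$. Hence $\mathcal E\lesssim\|g\|^{2n}Z^n/T$.
\end{proof}

\subsection{The spectral side}
By \eqref{parseval} there are vectors $v_a(\sigma)$ such that, for any compactly supported spherical measure $f$ on the group away from $q$,
\begin{equation}\label{spectral}
(q^n-1)\langle\rho(f)\Po_a,\Po_{a'}\rangle=\int_{\X_n}\hat f(\sigma)\langle v_a(\sigma),v_{a'}(\sigma)\rangle\,d\sigma .
\end{equation}
Here $\hat f(\sigma)$ is the eigenvalue of $f$ on the spherical vector of $\tilde\sigma$. Only $\sigma$ with $q_\sigma\mid q$ and $\sigma_\infty$ spherical occur. For $\pi\in\F_q$ only the newvector contributes, and for $F=F'$ the formulae of \S\ref{forms} give
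\begin{equation}\label{newweight}
\langle v_a(\pi),v_{a'}(\pi)\rangle=c_nq^{-n}\big(1+O(q^{2\theta-1})\big)J(\pi)D_a(\pi)\overline{D_{a'}(\pi)}
\end{equation}
with a constant $c_n>0$.

Let $\mathcal D$ be the invariant differential operator for which replacing $F$ by $\mathcal DF$ multiplies $v_a(\sigma)$ by $n-\sum\mu_j^2$. This factor is $\asymp1+|\mu|^2$ in modulus on the tube $|\Re\mu_j|\le1/2$.

\begin{lemma}\label{discard}
There is $\delta>0$ such that, for $Z\le q^\delta$,
$$\int_{\X_n\setminus\F_q}\|v_a(\sigma)\|^2d\sigma\ll q^{-\delta}.$$
\end{lemma}

\begin{proof}
Proposition \ref{geometric}, applied to $\mathcal D^BF$ with $B$ large, disposes of the $\sigma$ with $|\mu|>q^\epsilon$. Since $q$ is prime, every remaining $\sigma\notin\F_q$ has a cuspidal summand of conductor one. We write it as $\tau\otimes|\det|^{it}$, where $t\lesssim1$ and $\tau$ comes from a list of $\lesssim1$ representations. The length of the list is bounded using Theorem \ref{upper} and $\ell(\tau)\lesssim 1$.

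Fix $\tau$ and $2\le U<q$. For each prime $p\le U$ choose a Satake parameter $z_p$ of $\tau$ with $|z_p|\ge1$, and consider the amplifier
$$\mathsf A_t(\sigma):=\sum_{p\le U}\Big(1-\det\big(1-z_p^{-1}p^{it}A_p(\sigma)\big)\Big).$$
If $\tau\otimes|\det|^{it}$ is a summand of $\sigma$, then every determinant vanishes and $\mathsf A_t(\sigma)\gtrsim U$.

On the other hand, $\mathsf A_t$ and $\partial_t\mathsf A_t$ are linear combinations, with coefficients $\lesssim1$, of the elementary symmetric functions of the $A_p(\sigma)$. So each is $\hat f$ for a measure $f$ whose mass and whose support have size $U^{O(1)}$. The Hecke operator for the $i$-th elementary symmetric function acts on the coefficients of $\W_a$ by Pieri's rule, adding a vertical strip of size $i$ to $\lambda_p$ \cite{Sh}. Under these operations each $\lambda$ has $O(U)$ successors, and each successor has $O(\log q)$ predecessors. Hence $\|\rho(f)\W_a\|^2\lesssim U$. Proposition \ref{geometric} and \eqref{spectral} give
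$$\int_{\X_n}\big(|\mathsf A_t|^2+|\partial_t\mathsf A_t|^2\big)\|v_a\|^2d\sigma\lesssim U+(ZU)^{O(1)}q^{-1/2n}.$$
Integrate over $t\lesssim1$, use Sobolev's inequality in $t$, and sum over $\tau$. The integral in the lemma is then $\lesssim U^{-1}+(ZU)^{O(1)}q^{-1/2n}$. We take $U$ to be a small power of $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{orth}]
Take $F'=F$. Proposition \ref{geometric}, Lemma \ref{discard}, \eqref{spectral}, \eqref{newweight} and Cauchy--Schwarz give
$$c_nq^{-n}\int_{\F_q}D_a\overline{D_{a'}}\,J\,d\pi=\|F\|_2^2\langle a,a'\rangle+O(q^{-\delta}).$$
The case $k=0$ evaluates $\int J\,d\pi$, and we divide.
\end{proof}

\subsection{Archimedean weights}
Theorem \ref{orth} for $\mathcal D^BF$ shows that $\E(1+|\mu|)^B|D_a|^2\lesssim1$ for every $B$. Likewise $\E(1+|\mu|)^B\ll1$. We apply Lemma \ref{gram} when $|\mu|\le q^\epsilon$, and the convexity bound otherwise. For $1\le k\le 2n-1$ this gives
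\begin{equation}\label{absolute}
\E\,(1+|\mu|)^B\sup_{u\in i\R}|w_0(u)^2L(1/2+u,\pi)|^{2k}\lesssim1 .
\end{equation}

\begin{prop}\label{weights}
Fix $\theta<\theta'<1/2$ and $B$. Let $h$ be symmetric and holomorphic on $|\Re\mu_j|\le\theta'$, with $|h(\mu)|\le(1+|\mu|)^B$. There is $\delta>0$ such that, uniformly in $h$ and for $Z\le q^\delta$,
$$\E\,h(\mu)D_a\overline{D_{a'}}=\langle a,a'\rangle\,\E h(\mu)+O(q^{-\delta}).$$
Moreover $\E h(\mu)=c(h)+O(q^{-\delta})$, with $c(h)$ independent of $q$.
\end{prop}

\begin{proof}
Write $h=(n-\sum\mu_j^2)^{B'}h_1$ with $B'$ large. Then $h_1(\mu)=\int_{\R^n}\check h(y)e^{y\cdot\mu}dy$, where $\check h$ and its derivatives of order at most $n^2+n$ are $\ll e^{-\theta'\sum|y_j|}$. Truncate $\check h$ smoothly and symmetrically to $|y|\le r$, where $r\ge2$. This changes $h_1$ by $O(e^{-cr})$ on $|\Re\mu_j|\le\theta$.

By the Paley--Wiener theorem and the inversion formula for the spherical transform \cite[Chapter IV]{He}, the truncated function is $\hat f$ for a bounded spherical function $f$ on $G_n(\R)$ supported on $\|g\|\le e^{O(r)}$. Repeat the proof of Theorem \ref{orth} with $\rho(f)$ inserted, and with archimedean components $\mathcal D^{B'}F$ and $F$. We obtain
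$$\E\,hD_a\overline{D_{a'}}=c_r\langle a,a'\rangle+O\big(q^\epsilon e^{-cr}+e^{O(r)}q^{-\delta}\big),$$
where $c_r=\langle\rho(f)\mathcal D^{B'}F,F\rangle/\|F\|_2^2$. For $k=0$ this reads $\E h=c_r+O(e^{-cr}+e^{O(r)}q^{-\delta})$. Letting $q\to\infty$ shows that $c_r=c(h)+O(e^{-cr})$ for some $c(h)$. Both claims follow on taking $r$ to be a small multiple of $\log q$.
\end{proof}

\section{Proof of Theorems \ref{moment} and \ref{shifted}}

\begin{proof}[Proof of Theorem \ref{shifted}]
Let $\mathbf R(u):=\sum_SZ_S(u)X_S(u)$. The product $\mathbf R(u)\prod_{i>k}X(u_i)$ is symmetric in $u$, and it has at most simple poles along the hyperplanes $u_i=u_j$. So it has no poles, and $\mathbf R$ is holomorphic for $|\Re u_i|\le c$. In this tube each $\Delta(u)Z_S(u)$ is also holomorphic and of polynomial growth. Put $\mathbf w(u):=\prod_iw_0(u_i)$ and
$$\Psi(u):=\Delta(u)\mathbf w(u)^4\,\E\big(\mathbf L_{S_0}(u)-\mathbf R(u)\big),\qquad\hat\Psi(y):=\int_{(i\R)^{2k}}\Psi(u)e^{y\cdot u}q^{-\sum_{i>k}u_i}du .$$
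We claim that $\hat\Psi(y)\ll q^{-\delta}$ for all $y\in\R^{2k}$.

Twisting $\pi$ by $|\det|^{it}$ has the same effect on $\mathbf L_{S_0}$ and $\mathbf R$ as adding $it$ to every $u_i$. Undo this shift in the $u$-integral. The integral along each line of $\F_q$ then becomes
$$\int_\R J(\pi\otimes|\det|^{it})\prod_iw_0(u_i-it)^4\,e^{-it(\sum y_i-k\log q)}dt .$$
The functions $J$ and $w_0$ here are Fourier transforms of functions with bounded support. So $\hat\Psi(y)=0$ unless
\begin{equation}\label{balance}
\sum_iy_i=k\log q+O(1).
\end{equation}

Assume \eqref{balance}, and let $S$ be the set of indices of the $k$ smallest $y_i$. For any $S'$ we can write
$$X_{S'}(u)q^{-\sum_{i>k}u_i}=q^{-\sum_{i\notin S'}u_i}\,\Gamma_{S'}(u,\mu).$$
The quotient of gamma functions $\Gamma_{S'}$ is symmetric in $\mu$. It is holomorphic and of polynomial growth for $|\Re u_i|\le c$ and $|\Re\mu_j|\le\theta'$.

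Consider first a term $S'\ne S$ of $\mathbf R$. Choose $i\in S\setminus S'$ and $j\in S'\setminus S$, so that $y_i\le y_j$. Moving to $\Re u_i=c$ and $\Re u_j=-c$ bounds the contribution of this term to $\hat\Psi(y)$ by $q^{-c}e^{c(y_i-y_j)}\le q^{-c}$.

Since $\mathbf L_{S_0}=X_S\mathbf L_S$, what remains is the contribution of $X_S(\mathbf L_S-Z_S)$. By Fourier inversion,
$$\mathbf w(u)\Gamma_S(u,\mu)=\int_{\R^{2k}}h_z(\mu)e^{z\cdot u}dz,\qquad h_z(\mu)\ll e^{-c|z|}(1+|\mu|)^{O(1)},$$
for $|\Re\mu_j|\le\theta'$. The remaining contribution is therefore
\begin{equation}\label{last}
\int_{\R^{2k}}\E\Big[h_z(\mu)\int_{(i\R)^{2k}}\Delta(u)\mathbf w(u)^3\big(\mathbf L_S(u)-Z_S(u)\big)\prod_{i\in S}M_i^{u_i}\prod_{i\notin S}M_i'^{\,-u_i}\,du\Big]dz,
\end{equation}
where $M_i:=e^{y_i+z_i}$ and $M_i':=qe^{-y_i-z_i}$. Fix a small $\xi>0$. By \eqref{absolute}, the range $|z|>\xi\log q$ contributes $\lesssim q^{-c\xi}$.

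Let $|z|\le\xi\log q$. Our choice of $S$ gives $M_*M_*'\ll q^{1+O(\xi)}$, and \eqref{balance} gives $(M/M')^{\pm1}\ll q^{O(\xi)}$. Hence
$$M_*M^{1/k}\ll q^{1+O(\xi)},\qquad M'_*M'^{\,1/k}\ll q^{1+O(\xi)}.$$
Up to sign, $\Delta(u)$ is the product of the Vandermonde determinants for $S$ and its complement with $\prod_{i\in S,\,j\notin S}(u_i-u_j)$. Expand this last factor into monomials. Since $L(s,\pi)$ is entire, \eqref{Da} shows that the $u$-integral of the term $\mathbf L_S$ in \eqref{last} is a fixed linear combination of products $D_a\overline{D_{a'}}$. The sequences $a,a'$ have $w=w_0^3$ and lengths $M_i$, $M'_i$.

The $u$-integral of the term $Z_S$ is the same combination of the $\langle a,a'\rangle$. To see this, move to $\Re u_i=1$ for $i\in S$ and to $\Re u_i=-1$ for $i\notin S$. No pole of $\Delta Z_S$ is met. Then use Cauchy's identity and the orthonormality of the Schur polynomials on $\mathrm U(n)$. For small $\xi$, Proposition \ref{weights} now bounds this part of \eqref{last} by $q^{-\delta}$. The claim follows.

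Shifting contours also gives the crude bound $\hat\Psi(y)\ll q^{O(1)}e^{-c|y|}$. Combining the two bounds, Fourier inversion yields $\Psi(u)\ll q^{-\delta}$ for $u\ll1/\log q$. On the polycircle $|u_j|=jA/\log q$, with $A$ fixed, we have $\mathbf w\gg1$ and $\Delta\gg(\log q)^{-O(1)}$. So $\E(\mathbf L_{S_0}-\mathbf R)\ll q^{-\delta}$ there, and also inside by the maximum principle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moment}]
Take $u=0$ in Theorem \ref{shifted}. The value $\mathbf R(0)$ is a polynomial in $\log q$ of degree $k^2$. Its coefficients are symmetric polynomials in the logarithmic derivatives of $\Gamma_\R$ at the points $1/2\pm\mu_j$. By Proposition \ref{weights}, their averages are constants up to $O(q^{-\delta})$.

The leading coefficient is the value at $0$ of $Z_S(u)/\prod\zeta(1+u_i-u_j)$, which is the Euler product in the theorem, multiplied by
$$\lim_{u\to0}\ \sum_{|S|=k}\frac{e^{-\sum_{j\notin S}u_j}}{\prod_{i\in S,\,j\notin S}(u_i-u_j)}=\prod_{j=0}^{k-1}\frac{j!}{(j+k)!}.$$
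This last identity is the computation of \cite[\S\S2.5--2.7]{CFKRS}.
\end{proof}

\begin{thebibliography}{CFKRS}
\bibitem[BPCZ]{BPCZ} R. Beuzart-Plessis, P.-H. Chaudouard, M. Zydor, \emph{The global Gan--Gross--Prasad conjecture for unitary groups: the endoscopic case}, Publ. Math. IH\'ES 135 (2022).
\bibitem[Bl]{Bl} V. Blomer, \emph{Density theorems for $\GL(n)$}, Invent. Math. 232 (2023).
\bibitem[CL]{CL} V. Chandee, X. Li, \emph{The sixth moment of automorphic $L$-functions}, Algebra Number Theory 11 (2017).
\bibitem[CLMR]{CLMR} V. Chandee, X. Li, K. Matom\"aki, M. Radziwi\l\l, \emph{The eighth moment of Dirichlet $L$-functions II}, Duke Math. J. 173 (2024).
\bibitem[CFKRS]{CFKRS} J. B. Conrey, D. Farmer, J. Keating, M. Rubinstein, N. Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math. Soc. 91 (2005).
\bibitem[CIS]{CIS} J. B. Conrey, H. Iwaniec, K. Soundararajan, \emph{The sixth power moment of Dirichlet $L$-functions}, Geom. Funct. Anal. 22 (2012).
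\bibitem[DGH]{DGH} A. Diaconu, D. Goldfeld, J. Hoffstein, \emph{Multiple Dirichlet series and moments of zeta and $L$-functions}, Compositio Math. 139 (2003).
\bibitem[HB]{HB} D. R. Heath-Brown, \emph{A mean value estimate for real character sums}, Acta Arith. 72 (1995).
\bibitem[He]{He} S. Helgason, \emph{Groups and geometric analysis}, Academic Press, 1984.
\bibitem[Hu]{Hu} M. N. Huxley, \emph{The large sieve inequality for algebraic number fields II}, Proc. London Math. Soc. 21 (1970).
\bibitem[IL]{IL} H. Iwaniec, Xiaoqing Li, \emph{The orthogonality of Hecke eigenvalues}, Compositio Math. 143 (2007).
\bibitem[J]{J} H. Jacquet, \emph{Distinction by the quasi-split unitary group}, Israel J. Math. 178 (2010).
\bibitem[JPSS]{JPSS} H. Jacquet, I. Piatetski-Shapiro, J. Shalika, \emph{Conducteur des repr\'esentations du groupe lin\'eaire}, Math. Ann. 256 (1981).
\bibitem[JS]{JS} H. Jacquet, J. Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. 103 (1981).
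\bibitem[Ja]{Ja} S. Jana, \emph{Applications of analytic newvectors for $\GL(n)$}, Math. Ann. 380 (2021).
\bibitem[Ja2]{Ja2} S. Jana, \emph{The second moment of $\GL(n)\times\GL(n)$ Rankin--Selberg $L$-functions}, Forum Math. Sigma 10 (2022).
\bibitem[JN]{JN} S. Jana, P. D. Nelson, \emph{Analytic newvectors for $\GL_n(\R)$}, arXiv:1911.01880.
\bibitem[KS]{KS} J. Keating, N. Snaith, \emph{Random matrix theory and $\zeta(1/2+it)$}, Comm. Math. Phys. 214 (2000).
\bibitem[Li]{Li} Xiannan Li, \emph{Upper bounds on $L$-functions at the edge of the critical strip}, IMRN (2010).
\bibitem[LRS]{LRS} W. Luo, Z. Rudnick, P. Sarnak, \emph{On the generalized Ramanujan conjecture for $\GL(n)$}, Proc. Sympos. Pure Math. 66 (1999).
\bibitem[Ma]{Ma} N. Matringe, \emph{Essential Whittaker functions for $\GL(n)$}, Doc. Math. 18 (2013).
\bibitem[Mo]{Mo} A. Molev, \emph{Yangians and classical Lie algebras}, Amer. Math. Soc., 2007.
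\bibitem[MS]{MS} W. M\"uller, B. Speh, \emph{Absolute convergence of the spectral side of the Arthur trace formula for $\GL_n$}, Geom. Funct. Anal. 14 (2004).
\bibitem[Ne]{Ne} P. D. Nelson, \emph{Bounds for standard $L$-functions}, arXiv:2109.15230.
\bibitem[Sa]{Sa} W. Sawin, \emph{A representation theory approach to integral moments of $L$-functions over function fields}, Algebra Number Theory 14 (2020).
\bibitem[Sh]{Sh} T. Shintani, \emph{On an explicit formula for class-1 Whittaker functions on $\GL_n$ over $p$-adic fields}, Proc. Japan Acad. 52 (1976).
\bibitem[Ya]{Ya} L. Yang, \emph{Relative trace formula, subconvexity and quantitative nonvanishing of Rankin--Selberg $L$-functions for $\GL(n+1)\times\GL(n)$}, arXiv:2309.07534.
\bibitem[Yo]{Yo} M. P. Young, \emph{The large sieve for self-dual Eisenstein series of varying levels}, preprint, 2022.
\end{thebibliography}

\end{document}
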